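# The fine geometric expansion of the twisted trace formula in characteristic $p>0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Labesse and Lemaire established the twisted trace formula over a function field, with a fine spectral side and a coarse geometric side. We prove the fine geometric expansion for every twisted space and every $p$: each coarse term is a combination of absolutely convergent local weighted orbital integrals. In general the coefficients depend on the level and the support of the test function. For $\mathrm{SL}(2)$ and $p=2$ we show that no expansion with fixed coefficients exists. The main local result, valid in every characteristic, is that the orbital integrals of elements algebraic over the global field converge and are dense among invariant distributions.

## Introduction

### Historical background

Over a number field, the geometric side of the trace formula first appears as a sum of distributions $J_{\mathfrak o}$ indexed by semisimple classes. Arthur [A2, A3, A4] wrote each $J_{\mathfrak o}$ as a finite combination of local weighted orbital integrals. The invariant and stable formulas start from this *fine expansion*; see [LW] and [MW] for twisted spaces.

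Arthur's proof uses the Jordan decomposition, the finiteness of the set of local unipotent classes, and the theorem of Deligne and Ranga Rao [Ra] that orbital integrals converge. In small characteristic the first two fail and the third is open.

### Function fields

#### Earlier work

Labesse and Lemaire [LL] proved the identity $\sum_{\mathfrak o}\mathbf J_{\mathfrak o}(f)=\mathbf J_{\rm spec}(f)$. They made explicit the spectral side and the contributions of primitive and quasi-semisimple classes. Lemaire [Le] decomposed the untwisted unipotent term along Hesselink strata, leaving aside its expression by local distributions and the descent to it. Labesse [La] treated $\mathrm{SL}(2)$ in all characteristics. Locally, orbital integrals are known to converge for inner forms of $\mathrm{GL}(n)$ [DKV], for unitary groups [KP], and under restrictions on $p$ [Mc].

#### Results and remaining questions

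We work in the full generality of [LL]. Let $S$ be a large finite set of places and $f\in C_c^\infty(\widetilde G(F_S))$. Theorem 7.1.1 gives finitely supported coefficients $a_n^{\widetilde M}$ such that
$$\mathbf J_{\mathfrak o}(f)=\sum_{\widetilde M}\frac{w(\widetilde M)}{w(\widetilde G)}\sum_\gamma a_n^{\widetilde M}(\gamma)\,J_{\widetilde M}^{\widetilde G}(\gamma,f)\qquad\text{for } n\ge n(f).$$
Here $\gamma$ runs over local conjugacy classes with the same invariants as $\mathfrak o$, and $n(f)$ depends only on the level and support of $f$. The same coefficients serve for all Levi subspaces of $\widetilde G$.

When there are finitely many such classes, the index $n$ can be dropped. In general it cannot: for $\mathrm{SL}(2)$ and $p=2$, the unipotent term is not a measure (Proposition 7.2.1).

Three things are not proved here.

- We neither compute the coefficients nor show, as Arthur does, that they can be carried by classes of $F$-rational points.
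- We prove convergence of orbital integrals only for elements algebraic over $F$. These suffice for the expansion.
- We do not compare the weighted integrals attached to different auxiliary cocharacters in 5.2. The theorem holds for each choice.

### Organization of the text

No descent to centralizers is used.

**Part I** deals with inseparable orbits. We use the finite stages of Kato's relative perfection [Ka], and prove a specialization theorem for torsors over certain valuation rings of higher rank. Related theorems are known over $k[[t]]$ [FG], over geometrically regular rings [BCS], and for reductive groups over valuation rings [Gu]. Lemma 2.2.1 is modelled on the residue construction of [FG].

**Part II** is about local distributions, but the convergence proof is global. Either a class is induced, or it meets each coset of a unipotent radical in a thin set, and then its global contribution converges. Counting of this kind comes from [CL], [FL] and [Le].

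**Part III** follows the induction of [A2], with a density theorem in place of the finiteness of orbits.

# Part I. Orbits over imperfect fields

## 1. Frobenius coordinates

### 1.1. Notation

We keep the notation and hypotheses of [LL]. Thus $F$ is a function field with constant field $\mathbb F_q$, and $(\widetilde G,G)$ is a twisted space with $G$ connected reductive. The unitary character $\omega$ of $G(\mathbb A)$ is trivial on $A_{\widetilde G}(\mathbb A)G(F)$. The automorphism $\theta=\mathrm{Int}\,\delta_0$ preserves $(P_0,M_0)$.

Schemes are of finite type. We write $\gamma^x=x^{-1}\gamma x$ and $f^x(\gamma)=f(x\gamma x^{-1})$. Unipotent radicals carry $A_0$-equivariant affine coordinates [LL, proof of 9.1.1].

In Chapters 1–4 we fix a place $v$ and put $k=F_v$. Let $F^h$ be the algebraic closure of $F$ in $k$; it is separable over $F$. A point with values in $F^h$ is called *algebraic*. For every $F$-scheme $X$, the algebraic points are dense in $X(k)$ [Gr].

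### 1.2. The schemes $X^{[r]}$

Fix $t\in F\smallsetminus F^p$. A field $E\supset F$ is *admissible* if $\{t\}$ is a $p$-basis of $E$. The fields $F$ and $k$ are admissible, and the property passes to separable algebraic extensions and to ultrapowers. For $r$ a power of $p$, each $x\in E$ is uniquely $\sum_{j<r}t^jx_j^r$. The coordinates $x_j$ are additive, and continuous when $E=k$.

For an $E$-algebra $A$, make $A^{[r]}=A[\tau]/(\tau^r-t)$ an $E$-algebra through $x\mapsto\sum x_j\tau^j$. For an affine $E$-scheme $X$, the functor $A\mapsto X(A^{[r]})$ is a Weil restriction, represented by an affine scheme $X^{[r]}$. This construction preserves fibre products and smooth connected groups, and $(X^{[r]})^{[r']}=X^{[rr']}$.

The $r$-th power map $A^{[r]}\to A$ induces a morphism $\pi:X^{[r]}\to X$. It is bijective on points over admissible fields, and we identify these points.

Let $X^\natural$ be the Zariski closure of $X(E^s)$. It is the largest geometrically reduced closed subscheme of $X$, and it is a smooth subgroup when $X$ is a group [CGP, C.4.1].

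**Lemma 1.2.1.** *For $r$ large, $\pi$ factors through $X^\natural$.*

*Proof.* Let $B=\varinjlim\mathcal O(X^{[r]})$. Suppose that $\sum_{j<p}t^jb_j^p=0$ in $B$, hence in some $\mathcal O(X^{[r]})$. The universal point gives a ring homomorphism $\rho:\mathcal O(X^{[r]})\to\mathcal O(X^{[rp]})^{[p]}$ with $\rho(t)=\tau$ and $\rho(b)^p=\pi^*b$. Applying it gives $\sum\tau^j\pi^*b_j=0$, so every $b_j$ vanishes in $B$.

Thus $B\otimes_EE^{1/p}$ is reduced, and $B$ is geometrically reduced. The kernel of $\mathcal O(X)\to B$ therefore defines a subscheme of $X^\natural$. This kernel is finitely generated, so it vanishes in some $\mathcal O(X^{[r]})$. ∎

### 1.3. Orbits

Let a smooth connected affine $E$-group $H$ act on the right on an affine scheme $X$. For $x\in X(E)$ with scheme-theoretic stabilizer $Z$, put $H_x=Z^\natural$. Let $Y_r(x)\subset X^{[r]}$ be the orbit of $x$ under $H^{[r]}$. It is locally closed.

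**Lemma 1.3.1.** (i) *For $r$ large, $\pi|_{Y_r(x)}$ lifts to an equivariant morphism $\psi:Y_r(x)\to H_x\backslash H$. For admissible $E'\supset E$ we have $Z(E')=H_x(E')$ and*
$$Y_r(x)(E')=xH(E'^s)\cap X(E').\tag{1}$$
(ii) *Let $E=E'=k$. The $H(k)$-orbits in the set* (1) *are open in it. Moreover, one $r$ makes* (1) *true for all $x\in X(k)$.*

*Proof.* We have $Y_r(x)=Z^{[r]}\backslash H^{[r]}$, so Lemma 1.2.1 gives $\psi$ and the equality $Z(E')=H_x(E')$. The map $H\to H_x\backslash H$ is smooth, so it is surjective on $E'^s$-points and open on $k$-points. This gives (1) and the openness.

Suppose that no uniform $r$ exists. For each $n$ there are then $x_n,y_n\in X(k)$ in one $H^{[p^n]}$-orbit which are not conjugate under $H(k^s)$. They define points $x,y$ over a non-principal ultrapower $\Omega$ of $k^s$. Lying in one $H^{[r]}$-orbit is a constructible condition, so it holds for $(x,y)$ and every $r$. By (i), $x$ and $y$ are conjugate under $H(\Omega)$. This contradicts Łoś's theorem. ∎

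## 2. Torsors over a valuation ring

### 2.1. Hypotheses

Let $R\supset k$ be a henselian valuation ring with residue field $k$, divisible value group $\Gamma$, and admissible fraction field $\mathbb L$. Write $x\mapsto\bar x$ for reduction. Since $\{t\}$ is a $p$-basis of the residue field, $X^{[r]}(R)=X(R)$. For $k_1/k$ finite separable, $R_1=R\otimes_kk_1$ has the same properties over $k_1$, with fraction field $\mathbb L_1$ and the same group $\Gamma$.

We use two remarks.

**(H)** If $Y$ is homogeneous under a smooth $k$-group $H$ with smooth stabilizers, every $y\in Y(R)$ equals $\bar yh$ with $h\in H(R)$. This is Hensel's lemma.

**(O)** In the situation of 1.3 with $E=k$, let $h\in H(\mathbb L)$. If $xh\in X(R)$ and its reduction lies in $xH(k^s)$, then the image of $h$ in $H_x\backslash H$ is an $R$-point. Indeed, $xh$ is an $R$-point of $Y_r(x)$, and we apply $\psi$.

### 2.2. Wound groups

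A smooth affine $k$-group is *wound* if it contains neither $\mathbb G_a$ nor $\mathbb G_m$. We quote four facts on smooth connected affine groups $H$.

- (a) $H$ is wound if and only if $H(k)$ is compact [Co, A.5.7].
- (b) The largest split unipotent normal subgroup $\mathscr R_{us}(H)$ commutes with separable extensions. If it is trivial and $H$ contains $\mathbb G_a$, then $H$ contains $\mathbb G_m$. If $H$ is reductive, each split unipotent subgroup lies in the unipotent radical of a parabolic $k$-subgroup [CGP, B.3.4, C.3.8].
- (c) Over any field, maximal split tori are rationally conjugate [CGP, C.2.3].
- (d) A wound unipotent $H\neq1$ has a nontrivial wound commutative $p$-torsion quotient by a smooth subgroup. Such a quotient stays wound over separable extensions. It is the zero locus of a $p$-polynomial whose principal part has no nontrivial zero [CGP, B.1, B.3].

**Lemma 2.2.1.** *Let $W$ be a smooth geometrically connected affine $k$-scheme, let $w\in W(k)$, and let $H$ be wound. Every morphism $\phi:W_{\mathbb L}\to H_{\mathbb L}$ with $\phi(w)=1$ is defined over $R$.*

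*Proof.* Choose generators $F_j$ of the algebra $k[H]$ vanishing at $1$. In formal coordinates at $w$, write $\phi^*F_j=\sum_{\alpha\ne0}c_{j\alpha}x^\alpha$. The $c_{j\alpha}$ span a finite-dimensional $k$-subspace of $\mathbb L$, so they have only finitely many valuations. If they all lie in $R$, then $\phi^*F_j\in k[W]\otimes R$, because $k[W]\to k[[x]]$ is injective.

Otherwise choose $e\in\mathbb L$ whose valuation is the maximum of $-\mathrm{val}(c_{j\alpha})/|\alpha|$. The series $\sum c_{j\alpha}e^{|\alpha|}x^\alpha$ have coefficients in $R$. Their reductions are polynomials, not all constant. They define a non-constant morphism from an affine space to $H$, which contradicts (a). ∎

### 2.3. Specialization

**Proposition 2.3.1.** *Let $H$ be a smooth affine $k$-group, let $\mathcal T$ be a right $H$-torsor over $k$, and put $H'=\mathrm{Aut}_H(\mathcal T)$.*

(i) *If $H$ and $H'$ are wound, then $\mathcal T(\mathbb L)=\mathcal T(R)$.*

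(ii) *If $\mathcal T(\mathbb L)\ne\emptyset$, then $\mathcal T(k)\neq\emptyset$.*

(iii) *The group $H(\mathbb L)$ is generated by $H(R)$ and the groups $B(\mathbb L)$, where $B$ runs over the split tori and the split unipotent $k$-subgroups of $H$.*

*Proof.* We prove (i) and (ii) by induction on $\dim H$. An $\mathbb L$-point of the finite étale scheme $\mathcal T/H^0$ is a $k$-point, so we may assume $H$ connected. Let $g\in\mathcal T(\mathbb L)$, and let $c_g:H_{\mathbb L}\to H'_{\mathbb L}$ be the isomorphism it defines. Choose $k_1/k$ finite Galois, splitting $\mathcal T$ and a maximal torus of $H$.

(i) If $H$ is a torus, then $\mathcal T(\mathbb L_1)/H(R_1)=X_*(H)\otimes\Gamma$. This group has no nonzero Galois invariant, since $H$ is anisotropic and $\Gamma$ is a $\mathbb Q$-vector space. So $g$ is integral.

Otherwise it suffices to find a smooth normal subgroup $N$ of smaller dimension such that $g$ is integral in $\mathcal T/N$. Indeed, by (H), $g$ then lies in $\mathcal T_0(\mathbb L)H(R)$, where $\mathcal T_0$ is the fibre over a $k$-point of $\mathcal T/N$. The induction hypothesis applies to $\mathcal T_0$.

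Suppose $H$ is commutative, with maximal torus $D\ne H$. The group $H/D$ is wound, by (a) and the finiteness of $H^1(k,D)$. Let $U=H/N$ be a quotient of $H/D$ as in (d). A non-integral point of $U(\mathbb L_1)$ would give, after rescaling the coordinates and reducing, a nontrivial zero of the principal part over $k_1$. So $U(\mathbb L_1)=U(R_1)$, and $g$ is integral in $\mathcal T/N$.

Suppose $H$ is not commutative, with scheme-theoretic centre $Z$. Let $V\subset k[H]$ be a finite-dimensional generating subspace stable under conjugation. Pullback by $c_g^{-1}$ defines an equivariant morphism $c:\mathcal T\to\mathrm{Hom}(V,V')$, for some finite-dimensional $V'\subset k[H']$. Every injective element of the target has stabilizer $Z$.

By Lemma 2.2.1, $c_g$ and its inverse are defined over $R$. So $c(g)$ is integral, with injective reduction. Fix $g_1\in\mathcal T(k_1)$. The reduction of $c(g)$ lies in the closure of $Y_r(c(g_1))$, and its orbit has the same dimension, so it lies in $Y_r(c(g_1))$. By Lemma 1.3.1 and (O) over $k_1$, we may take $N=Z^\natural$.

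(ii) Let $A$ be a maximal split torus of $H$. Put $C=Z_H(A)$ and $B=A\times\mathscr R_{us}(C)$. By (b), $C/B$ is wound. By Lemma 2.2.1, a nontrivial cocharacter of $(C/B)_{\mathbb L}$ would reduce to a nontrivial cocharacter over $k$. Hence $A_{\mathbb L}$ is a maximal split torus of $H_{\mathbb L}$. The same holds for a maximal split torus $A'\subset H'$.

If $H$ has a nontrivial normal subgroup $N$ which is split unipotent or a central split torus, then $\mathcal T/N$ has a $k$-point by induction. The fibre over it is an $N$-torsor, hence trivial.

Assume there is no such $N$. The same is then true of the inner form $H'$. If $A$ and $A'$ are trivial, both groups are wound and (i) applies. Otherwise, by (c), the scheme $\{g\in\mathcal T:c_g(A)=A'\}$ has an $\mathbb L$-point. It is a torsor under the smooth group $N_H(A)$, which has smaller dimension, and we conclude by induction.

(iii) By (ii), each component of $H$ with an $\mathbb L$-point has a $k$-point, so assume $H$ connected. A generic cocharacter of $A$ gives an open cell $U^-CU^+$ with $U^\pm$ split unipotent [CGP, 2.1.8, 2.1.10]. Its translates under the Zariski dense group $H(k)$ cover $H$. Finally, $(C/B)(\mathbb L)=(C/B)(R)$ by (i), and $C(R)$ maps onto this group because $B$ is split. So $C(\mathbb L)=C(R)B(\mathbb L)$. ∎

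# Part II. Orbital integrals

## 3. Convergence

### 3.1. Induced elements

This chapter does not use the hypothesis of [LL] on the action of $\theta$ on $\mathfrak a_G$. We may therefore replace $F$ by a finite extension inside $F^h$.

Let $\gamma\in\widetilde G(F)$. Fix $r$ as in Lemma 1.3.1(i) and put $Y=Y_r(\gamma)$. Call $\gamma$ *induced* if there are a proper standard parabolic subspace $\widetilde P=\widetilde MU$ and $\eta\in\widetilde M(F)$ such that

- $\eta U(F)$ contains a $G(F)$-conjugate of $\gamma$, and
- $\eta U^{[r]}$ lies in the closure of $Y$.

For dominant $\nu\in X_*(A_0)$, put $a_\nu=\nu(\varpi_v^{-1})$. Let $\|\nu\|$ be the norm of $\nu$ modulo $\mathfrak a_{\widetilde G}$.

**Lemma 3.1.1.** *Suppose $\gamma$ is not induced, and let $\Omega\subset\widetilde G(\mathbb A)$ be compact. There is $c>0$ such that the number of $G(F)$-conjugates $\delta$ of $\gamma$ with $\delta^{a_\nu}\in\Omega$ is*
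$$\ll\boldsymbol\delta_{P_0}(a_\nu)\,e^{-c\|\nu\|}.$$

*Proof.* Write such a $\delta$ as $g\delta_0$. Then $a_\nu^{-1}ga_{\theta\nu}$ is bounded, so $\langle\chi,\theta\nu-\nu\rangle=O(1)$ for every $F$-character $\chi$ of $G$.

For a simple root $\alpha$, take a highest vector $e$ in an $F$-representation, whose line has as stabilizer the maximal parabolic $P_\alpha$ omitting $\alpha$. Its weight $\varpi$ is a multiple of the fundamental weight. Apply $a_\nu^{-1}ga_{\theta\nu}$ to $e$. If $\mu$ is the weight of a nonzero component of $ge$, the product formula gives
$$\langle\varpi,\theta\nu\rangle\le\langle\mu,\nu\rangle+O(1)\le\langle\varpi,\nu\rangle+O(1).$$
Since $\theta$ permutes the fundamental weights, $\theta\nu-\nu$ is bounded. If $g\notin P_\alpha$, we can take $\mu\ne\varpi$, and then $\langle\alpha,\nu\rangle=O(1)$.

It follows that all these $\delta$ lie in $\widetilde Q(F)$, for a standard $\widetilde Q$ depending on $\nu$, and that $\nu$ is at bounded distance from a dominant element of $X_*(A_{\widetilde Q})$. After enlarging $\Omega$, we may assume $\nu\in X_*(A_{\widetilde Q})$. We may also assume that $\|\nu\|$ is large.

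Choose $\alpha$ maximizing $\langle\alpha,\nu\rangle$, so that $\langle\alpha,\nu\rangle\gg\|\nu\|$. Let $\widetilde P=\widetilde MU\supset\widetilde Q$ be the maximal parabolic subspace omitting the $\theta$-orbit of $\alpha$. Write $\delta=\eta_0u_1u$ with
$$\eta_0\in\widetilde M_Q(F),\qquad u_1\in(U_Q\cap M)(F),\qquad u\in U(F).$$
The element $\eta_0$ lies in a fixed finite set. A coordinate of weight $\beta$ of $u_1$ or $u$ lies in the Riemann–Roch space $L(D+\langle\beta,\nu\rangle v)$, for a fixed large divisor $D$. So the number of triples allowed by these conditions is $\ll\boldsymbol\delta_{P_0}(a_\nu)$.

Fix $\eta=\eta_0u_1$ such that $\eta U(F)$ contains a conjugate of $\gamma$. Since $\gamma$ is not induced, one of finitely many equations of the closure of $Y$ is nonzero on $\eta U^{[r]}$. So the admissible $u$ are zeros of a nonzero polynomial, of degree bounded independently of $\eta$, in the Frobenius coordinates of $u$.

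Every weight $\beta$ of $U$ satisfies $\langle\beta,\nu\rangle\gg\|\nu\|$. Hence each of the corresponding Riemann–Roch spaces contains the subgroup $\bigoplus_{j<r}t^jL(mv)^r$, with $m\gg\|\nu\|$. On a coset of the product of these subgroups, the Frobenius coordinates run over a product of translates of $L(mv)$. By the Schwartz–Zippel lemma, the proportion of zeros in each coset is $\ll q_v^{-m}$. ∎

### 3.2. The convergence theorem

If $V$ is a finite-dimensional space of regular functions with basis $(\phi_i)$, put $\|y\|_V=\max_i|\phi_i(y)|$.

We use a standard inequality [KT]. Let $\Phi:k^N\to k^m$ be a polynomial map of bounded degree, with coefficient norm $\|\Phi\|$, and let $C\subset k^N$ be compact. For $\epsilon$ small in terms of $N$ and the degree,
$$\int_C\|\Phi(u)\|^{-\epsilon}\,du\ll\|\Phi\|^{-\epsilon}.\tag{2}$$

**Theorem 3.2.1.** *Let $\gamma\in\widetilde G(k)$ be algebraic. Its centralizer in $G(k)$ is unimodular, and the invariant measure $\mu_\gamma$ on its class is a Radon measure on $\widetilde G(k)$.*

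*If $V\subset F^h[\widetilde G]$ is finite-dimensional, $G$-stable and not identically zero at $\gamma$, then $\|y\|_V^{-\epsilon}$ is locally $\mu_\gamma$-integrable for some $\epsilon>0$.*

*Proof.* We may assume that $\gamma$ and $V$ are defined over $F$, and we use induction on $\dim G$. It suffices to construct an invariant Radon measure $\sigma$ on $\widetilde G(k)$ which gives positive mass to the class of $\gamma$, and for which $\|y\|_V^{-\epsilon}$ is locally integrable. The restriction of $\sigma$ to the class is then a nonzero invariant measure on that homogeneous space. This proves unimodularity, and shows that $\mu_\gamma$ is bounded by a multiple of $\sigma$.

*Suppose $\gamma$ is induced* from $(\widetilde P,\eta)$. Put
$$\sigma(f)=\int_{\mathbf K_v}\int_{U(k)}\int f\big((\eta'u)^x\big)\,d\mu_\eta(\eta')\,du\,dx .$$
This is a Radon measure by induction, and it is invariant by the Iwasawa decomposition.

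Let $\eta u_0$ be conjugate to $\gamma$. Since $Y$ is open in its closure, $\eta u\in Y(k)$ for $u$ near $u_0$. By Lemma 1.3.1(ii), $\eta u$ is $G(k)$-conjugate to $\gamma$ for $u$ near $u_0$. So the class of $\gamma$ has positive mass.

The coefficients of the polynomials $u\mapsto\phi(\eta'u)$, for $\phi\in V$, span an $M$-stable space of functions of $\eta'$ which does not vanish at $\eta$. The required integrability follows from (2) and the induction hypothesis.

*Suppose $\gamma$ is not induced.* By reduction theory [LL, 3.4], the quotient $\mathbf Y_G=A_{\widetilde G}(\mathbb A)G(F)\backslash G(\mathbb A)$ is covered by sets $\mathfrak S_\nu$, for $\nu$ dominant modulo $X_*(A_{\widetilde G})$. They have volume $\ll\boldsymbol\delta_{P_0}(a_\nu)^{-1}$, and $a_\nu^{-1}\mathfrak S_\nu$ stays in a fixed compact set.

Let $x\in\mathfrak S_\nu$, and let $\delta$ be a $G(F)$-conjugate of $\gamma$ with $\delta^x$ in a compact set $\Omega$. Then $\delta$ is bounded away from $v$, and $V$ does not vanish at $\delta$. The product formula gives $\|\delta\|_V\gg1$ at $v$, whence $\|(\delta^x)_v\|_V\gg e^{-c'\|\nu\|}$. By Lemma 3.1.1,
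$$\int_{\mathbf Y_G}\sum_\delta\mathbf 1_\Omega(\delta^x)\,\|(\delta^x)_v\|_V^{-\epsilon}\,dx\ll\sum_\nu e^{(c'\epsilon-c)\|\nu\|},$$
which is finite for small $\epsilon\geq 0$.

Let $f^v$ be the indicator of a compact open neighbourhood of $\gamma$ away from $v$. We can take
$$\sigma(f)=\int_{\mathbf Y_G}\sum_\delta(f\otimes f^v)(\delta^x)\,dx.\qquad∎$$

## 4. Density

### 4.1. Algebraic approximation

Consider pairs $i=(\Sigma,n)$, with $\Sigma\subset k$ finite and $n\ge1$. By [Gr], there is an $F$-homomorphism $\phi_i:F[\Sigma]\to F^h$ moving each element of $\Sigma$ by at most $q^{-n}$. Choose an ultrafilter refining the order filter on these pairs.

Let $\mathbb L$ be the corresponding ultrapower of $k$, and $R$ its ring of bounded elements. Then $R$ is a henselian valuation ring with residue field $k$. Its value group, an ultrapower of $\mathbb Z$ modulo $\mathbb Z$, is divisible.

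The $\phi_i$ define an $F$-algebra section $\iota:k\to R$ of the reduction map, which is the identity on $F^h$. We regard $R$ as a $k$-algebra **through $\iota$**, and Chapter 2 applies. A $k$-point $z$ of an $F$-scheme, viewed over $\mathbb L$, is thus represented by algebraic points $z_i$ tending to $z$.

### 4.2. The density theorem

For algebraic $\gamma$, let $O_\gamma(f)$ be the integral of $\omega(x)f(\gamma^x)$ over $G(k)$ modulo the centralizer. We set it equal to $0$ if $\omega$ is nontrivial on the centralizer. A function on a $G(k)$-space is *null* if it is a sum of functions $\omega(y)^{-1}g^y-g$, with $g$ locally constant of compact support. The $O_\gamma$ kill null functions.

**Theorem 4.2.1.** *Let $X\subset\widetilde G$ be a closed $G$-stable $F$-subscheme, and let $f\in C_c^\infty(X(k))$. If $O_\gamma(f)=0$ for all algebraic $\gamma\in X(k)$, then $f$ is null.*

*Proof.* Suppose $f$ is not null. Take the uniform $r$ of Lemma 1.3.1(ii). The set $X_d=\{z\in X(k):\dim Y_r(z)\le d\}$ is closed. Let $d$ be minimal such that $f|_{X_d}$ is not null. After subtracting a null function, we may assume that $f$ vanishes on $X_{d-1}$. By Lemma 1.3.1(ii), the $G(k)$-orbits in $W=X_d\smallsetminus X_{d-1}$ are closed in $W$.

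*Step 1: $f$ is not null on some orbit in $W$.* By compactness and Zorn's lemma, there is a minimal closed invariant $W_0\subset W$ on which $f$ is not null. By [BZ, 6.8, 6.15], it has a nonempty open invariant subset $W_1$ whose orbit space is Hausdorff and totally disconnected. By minimality, $f|_{W_0}$ differs by a null function from some $f_1\in C_c^\infty(W_1)$.

If $f$ were null on every orbit, so would be $f_1$, since the orbits are closed. Then $f_1$ would be null on an open and closed invariant neighbourhood of each orbit in $W_1$, and hence null. This is a contradiction.

Let $z$ be a point of the orbit found, and put $H=G_z$. This orbit carries a nonzero $\omega$-equivariant distribution. As $\omega$ is unitary, $H(k)$ is unimodular and $\omega$ is trivial on it. Moreover $f$ has compact support on the orbit, and its orbital integral $O_z(f)$ is nonzero.

We show that $O_{z_i}(f)\neq0$ for almost all $i$, which is the desired contradiction. Extend $f$ and $\omega$ to the ultrapower. Then $f(y)=f(\bar y)$ on $X(R)$, and $f=0$ outside $X(R)$. By Lemma 1.3.1, the ultraproduct of the centralizers $H_i\subset G(k)$ of the $z_i$ is $H(\mathbb L)$.

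*Step 2: $\omega$ is trivial on $H(\mathbb L)$.* We check this on the generators given by Proposition 2.3.1(iii).

- On $H(R)$, we have $\omega(h)=\omega(\bar h)=1$.
- If $B$ is split unipotent, 2.2(b) shows that each element of $B(\mathbb L)$ is conjugate to an element of $G(R)$ with trivial reduction.
- If $B$ is a split torus, it is $G(k)$-conjugate to a torus $B_1$ defined over $F^h$. Indeed, the $G(k)$-orbits on the scheme of homomorphisms $\mathbb G_m^n\to G$ are open, so they contain algebraic points. The group $B_1(\mathbb L)$ is the ultrapower of $B_1(k)$, on which $\omega$ is trivial.

*Step 3: if $x\in G(\mathbb L)$ and $f(z^x)\ne0$, then $x\in H(\mathbb L)G(R)$.* The point $z^x$ is integral. Its reduction lies in the closure of $Y_r(z)$ and not in $X_{d-1}$. It therefore lies in $Y_r(z)$, so it is $G(k^s)$-conjugate to $z$.

By (O) and (H), there is $x_1\in G(R)$ such that $xx_1^{-1}$ lies over a $k$-point of $H\backslash G$. The fibre over that point is an $H$-torsor with an $\mathbb L$-point. By Proposition 2.3.1(ii) it has a $k$-point, and Step 3 follows.

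*Step 4.* Let $K'\subset\ker\omega$ be a compact open subgroup fixing $f$. Write
$$\{x\in G(k):f(z^x)\neq0\}=\coprod_jH(k)x_jK',$$
a finite union. The reduction $H(R)\to H(k)$ is onto, and the ultrapower of any compact open subgroup of $G(k)$ is its preimage in $G(R)$. With Step 3, this shows that for almost all $i$,
$$\{x\in G(k):f(z_i^x)\neq0\}=\coprod_jH_ix_jK'.$$
For the same reason, $[H_i\cap K_1:H_i\cap K_2]=[H(k)\cap K_1:H(k)\cap K_2]$ for any fixed compact open subgroups $K_2\subset K_1$ and almost all $i$.

So the volumes of the sets $H_i\backslash H_ix_jK'$ are proportional to those of the sets $H(k)\backslash H(k)x_jK'$. By Step 2, $O_{z_i}(f)$ is a positive multiple of $O_z(f)$. ∎

Let $S$ be a finite set of places. A point over $F_S$ is *algebraic* if each of its components is. The quotient of $C_c^\infty(X(F_S))$ by null functions is the tensor product of the local quotients. Hence Theorem 4.2.1 also holds over $F_S$.

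## 5. Weighted orbital integrals

### 5.1. The nonsingular case

Give $\mathfrak a_{\widetilde M}^{\widetilde L}$ the measure for which $\mathcal B_{\widetilde M}/\mathcal B_{\widetilde L}$ has covolume $1$. Normalize Haar measures over $F_S$ so that the Iwasawa integration formulas hold. We write the definitions for $\widetilde G$; they apply to every Levi subspace.

Let $v_{\widetilde M}(x)$ be Arthur's weight, the volume of the convex hull of the points $-\mathbf H_{\widetilde P}(x)$ for $\widetilde P\in\mathcal P(\widetilde M)$. It is a polynomial in these points. For $\widetilde Q\in\mathcal F(\widetilde M_0)$, $y\in G(F_S)$ and $\eta\in\widetilde M_Q(F_S)$, put
$$u_{\widetilde Q}(k,y)=\int_{\mathfrak a_{\widetilde Q}^{\widetilde G}}\Gamma_{\widetilde Q}\big(H,-\mathbf H_{\widetilde Q}(ky)\big)\,dH,$$
$$f_{\widetilde Q,y}(\eta)=\boldsymbol\delta_{\widetilde Q}(\eta)^{1/2}\int_{\mathbf K_S}\int_{U_Q(F_S)}\omega(k)\,f\big((\eta u)^k\big)\,u_{\widetilde Q}(k,y)\,du\,dk .$$

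Let $\gamma\in\widetilde M(F_S)$ be algebraic. If $\omega$ is nontrivial on the centralizer $M^\gamma(F_S)$, all the integrals below are defined to be $0$. Let $\mu_\gamma^\omega$ be the measure defining $O_\gamma$ on $\widetilde M(F_S)$.

Suppose that $a\in A_{\widetilde M}(F_S)$ and that $D(a\gamma)=\det(1-\mathrm{Ad}(a\gamma)\,|\,\mathfrak g/\mathfrak m)$ is invertible. Put
$$J_{\widetilde M}(a\gamma,f)=|D(a\gamma)|^{1/2}\int_{M^\gamma(F_S)\backslash G(F_S)}\omega(x)\,f\big((a\gamma)^x\big)\,v_{\widetilde M}(x)\,dx.$$
Fix $\widetilde P=\widetilde MU$. For $\eta$ in the class of $\gamma$, the equation $(a\eta)^n=a\eta u$ has a unique solution $n=n(a\eta,u)\in U$, regular in $(a\eta,u)$. The usual change of variables gives
$$J_{\widetilde M}(a\gamma,f)=\iiint\boldsymbol\delta_{\widetilde P}(a\eta)^{1/2}\,\omega(k)\,f\big((a\eta u)^k\big)\,v_{\widetilde M}\big(n(a\eta,u)\big)\,dk\,du\,d\mu_\gamma^\omega(\eta).\tag{3}$$
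The element $n$ is bounded on the support of the integrand, so (3) converges by Theorem 3.2.1.

Write $x=lnk$ along $Q$. The product formula for $(\widetilde G,\widetilde M)$-families [A1, §§6, 8; LW, ch. 2] reads
$$v_{\widetilde M}(xy)=\sum_{\widetilde Q\in\mathcal F(\widetilde M)}v_{\widetilde M}^{\widetilde M_Q}(l)\,u_{\widetilde Q}(k,y),$$
where $l$ and $k$ depend on $\widetilde Q$. With the same change of variables it gives, for $\delta=a\gamma$,
$$\omega(y)^{-1}J_{\widetilde M}(\delta,f^y)-J_{\widetilde M}(\delta,f)=\sum_{\widetilde Q\in\mathcal F(\widetilde M),\ \widetilde Q\ne\widetilde G}J_{\widetilde M}^{\widetilde M_Q}(\delta,f_{\widetilde Q,y}).\tag{4}$$

### 5.2. The singular case

As in [A4], we let $a$ tend to $1$. For each $\widetilde M$, fix a cocharacter $\lambda$ of $A_{\widetilde M}$ on which no root of $A_{\widetilde M}$ in $G$ vanishes. We use the same $\lambda$ in every Levi subspace containing $\widetilde M$. Put $a_N=(\lambda(1+\varpi_v^N))_{v\in S}$. Then $D(a_N\gamma)$ is invertible for $N$ large.

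**Proposition 5.2.1.** *There is a polynomial $P_f$ such that $J_{\widetilde M}(a_N\gamma,f)=P_f(N)+o(1)$. Put $J_{\widetilde M}(\gamma,f)=P_f(0)$. Then*
$$J_{\widetilde M}(\gamma,f)=\iiint\boldsymbol\delta_{\widetilde P}(\eta)^{1/2}\,\omega(k)\,f\big((\eta u)^k\big)\,\mathbf w(\eta,u)\,dk\,du\,d\mu_\gamma^\omega(\eta).$$
*The weight $\mathbf w$ is a polynomial in logarithms of norms of polynomial maps, and the integral converges absolutely. Formula* (4) *holds for $\delta=\gamma$.*

*Proof.* The weight $v_{\widetilde M}(n)$ is a polynomial in finitely many quantities $\log\|\rho(n_v)^{-1}e\|$. Here $v\in S$, $e$ spans a line stable under some $P'$ with $\widetilde P'\in\mathcal P(\widetilde M)$, $\rho$ is an $F$-representation, and the norm is ultrametric and $\mathbf K_v$-invariant. Fix one of these quantities and work at $v$. We have
$$\rho\big(n(\lambda(\tau)\eta,u)\big)^{-1}e=\tau^{-b}D(\lambda(\tau)\eta)^{-b'}\,W(\tau,\eta,u),$$
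where $W$ is polynomial in $(\tau,u)$ and regular in $\eta$. The map $W$ is equivariant for conjugation of $(\eta,u)$ by $M$. The scalar factor is constant on the class of $\gamma$. At $\tau=1+\varpi_v^N$, the logarithm of its absolute value is affine in $N$ for $N$ large.

Let $(\tau-1)^j$ be the exact power of $\tau-1$ dividing $W(\tau,\gamma,\cdot)$. By equivariance, $W=(\tau-1)^jW'$ on the closure of the geometric orbit of $\gamma$. For $\eta$ in that orbit, $W'(\tau,\eta,\cdot)\neq0$ for $\tau$ outside a fixed finite set not containing $1$.

Choose a finite-dimensional $M$-stable space $V\subset F^h[\widetilde M]$ cutting out the boundary of the orbit in its closure. For bounded $\eta$ and $\tau$ near $1$, the Nullstellensatz gives
$$\|W'(\tau,\eta,\cdot)\|\gg\|\eta\|_V^{\,b''}.$$
By (2) and Theorem 3.2.1, the integral of $\|W'(\tau,\eta,u)\|^{-\epsilon}$ against $d\mu_\gamma\,du$ over a compact set is bounded, uniformly for $\tau$ near $1$. So are all the moments of $\log\|W'\|$.

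For $\tau=1+\varpi_v^N$, we have $\|W'(\tau,\eta,u)\|=\|W'(1,\eta,u)\|$ unless the right side is $\ll q_v^{-N}$. The exceptional set has measure $\ll q_v^{-\epsilon N}$. Outside these sets, the weight in (3) equals a polynomial in $N$ and the $\log\|W'(1,\eta_v,u_v)\|$, which does not depend on $N$ otherwise. By Cauchy–Schwarz, the exceptional sets contribute $o(1)$. The other factors in (3) are independent of $N$ for $N$ large.

This proves the expansion, with $\mathbf w$ the value of that polynomial at $N=0$. Taking constant terms in (4) for $\delta=a_N\gamma$ gives the last assertion. ∎

If $D(\gamma)$ is invertible, this is the integral of 5.1. In particular, $J_{\widetilde G}(\gamma,f)=O_\gamma(f)$.

# Part III. The fine geometric expansion

## 6. Formal properties of the coarse terms

### 6.1. The limit polynomial

Fix a class $\mathfrak o$ of primitive pairs. Take $S$ so large that, outside $S$, the group $\mathbf K_v$ is hyperspecial, normalized by $\delta_0$, and contained in $\ker\omega$. A function on $\widetilde L(F_S)$ is extended to $\widetilde L(\mathbb A)$ by the indicator of $\mathbf K^S\delta_0\cap\widetilde L(\mathbb A^S)$. This convention commutes with taking constant terms.

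For a Levi subspace $\widetilde L$, let $k^{\widetilde L,T}_{\mathfrak o}$ be the sum of the truncated kernels of [LL, 9.1] over the classes of $\widetilde L$ contained in $\mathcal O_{\mathfrak o}$. For $Z\in\mathcal A_{\widetilde L}$, let $J^{\widetilde L,T}(Z;f)$ be its integral over
$$\{x\in L(F)\backslash L(\mathbb A):\mathbf H_{\widetilde L}(x)=Z\}.$$
This converges absolutely for $T$ sufficiently regular, whatever $\omega$ is [LL, 9.1.2].

Translation by $a\in A_{\widetilde L}(\mathbb A)$ multiplies the kernel by $\omega(a)$. The character $\omega$ has finite order on $A_{\widetilde L}(\mathbb A)$, because the product of the conjugates of $a$ under the Weyl group of $A_{\widetilde M_0}$ lies in $A_{\widetilde G}(\mathbb A)$. So $J^{\widetilde L,T}(Z;f)$ is periodic in $Z$. Its mean in $Z$ is zero unless $\omega$ is trivial on $A_{\widetilde L}(\mathbb A)$. Let $\mathcal L_\omega$ be the set of $\widetilde L\supset\widetilde M_0$ with that property. It is closed under passing to larger Levi subspaces.

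The proof of [LL, 11.1.1] expresses $J^{\widetilde L,T}(Z;f)$ by sums of periodic functions over the lattice points of polytopes. The walls of these polytopes have fixed rational directions and move linearly with $T$. So for sufficiently regular real $T$, it is a finite sum $\sum p_j(T)\psi_j(T)$. The $p_j$ are polynomials, and the $\psi_j$ are piecewise polynomial and periodic for a rational lattice.

Replace each $\psi_j$ by its mean. By convergence of Riemann sums, the result is the limit polynomial of [LL, 11.3]. For $\widetilde L\in\mathcal L_\omega$, let $\mathbf J^{\widetilde L}_{\mathfrak o}(f)$ be its value at the central point $T_0$, summed over $Z\in\mathcal A_{\widetilde L}/\mathcal B_{\widetilde L}$. For other $\widetilde L$, put $\mathbf J^{\widetilde L}_{\mathfrak o}=0$.

Thus $\mathbf J^{\widetilde G}_{\mathfrak o}$ is the distribution of [LL, 11.3.1]. As explained there, these distributions do not depend on the minimal parabolic subspace with Levi component $\widetilde M_0$.

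### 6.2. Behaviour under conjugation

Let $w(\widetilde L)$ be the number of minimal parabolic subspaces of $\widetilde L$ with Levi component $\widetilde M_0$. It is the order of the group $\widetilde{\mathbf W}^L$ of [LL]. We need the limiting form of [LL, 11.2.1].

**Proposition 6.2.1.** *For $\widetilde L\in\mathcal L_\omega$ and $y\in L(F_S)$,*
$$\omega(y)^{-1}\mathbf J^{\widetilde L}_{\mathfrak o}(f^y)-\mathbf J^{\widetilde L}_{\mathfrak o}(f)=\sum_{\widetilde Q\in\mathcal F^{\widetilde L}(\widetilde M_0),\ \widetilde Q\neq\widetilde L}\frac{w(\widetilde M_Q)}{w(\widetilde L)}\,\mathbf J_{\mathfrak o}^{\widetilde M_Q}(f_{\widetilde Q,y}).\tag{5}$$

*Proof.* We may take $\widetilde L=\widetilde G$. In the integral of the truncated kernel of $f^y$, substitute $x\mapsto xy$. Then use $\mathbf H_{\widetilde P}(xy)=\mathbf H_{\widetilde P}(x)+\mathbf H_{\widetilde P}(k_xy)$, where $k_x$ is the Iwasawa component of $x$, together with the identity [LW, 2.9.4]
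$$\hat\tau_{\widetilde P}(H-H')=\sum_{\widetilde Q\supset\widetilde P}(-1)^{a_{\widetilde Q}-a_{\widetilde G}}\,\hat\tau_{\widetilde P}^{\widetilde Q}(H)\,\Gamma_{\widetilde Q}(H,H').$$
After division by $\omega(y)$, we obtain a sum over standard $\widetilde Q$. The term $\widetilde Q=\widetilde G$ is the truncated integral of $f$. By the Iwasawa decomposition, each other term is
$$\int_{\mathbf K_S}\omega(k)\sum_{Z\in\mathcal A_{\widetilde Q}/\mathcal B_{\widetilde G}}\Gamma_{\widetilde Q}\big(Z-T,-\mathbf H_{\widetilde Q}(ky)\big)\,J^{\widetilde M_Q,T}(Z;f_k)\,dk,$$
where $f_k(\eta)=\boldsymbol\delta_{\widetilde Q}(\eta)^{1/2}\int f((\eta u)^k)\,du$. The factor $\boldsymbol\delta_{\widetilde Q}^{1/2}$ may be inserted by the product formula.

The function $\Gamma_{\widetilde Q}$ depends only on $T_{\widetilde Q}$, and the last factor only on $T^{\widetilde Q}$. So the means can be taken separately. Let $\Lambda$ be a lattice of periods in $Z$. The sum of $\Gamma_{\widetilde Q}$ over a coset of $\Lambda$ has mean $u_{\widetilde Q}(k,y)/\mathrm{covol}(\Lambda)$.

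If $\widetilde M_Q\notin\mathcal L_\omega$, the sum over cosets vanishes. Otherwise we may take $\Lambda=\mathcal B_{\widetilde Q}/\mathcal B_{\widetilde G}$, which has covolume $1$. The projection $T_0^Q$ is the central point of $M_Q$. So in both cases, the limit polynomial of this term takes the value $\mathbf J^{\widetilde M_Q}_{\mathfrak o}(f_{\widetilde Q,y})$ at $T_0$.

Finally, average over the $w(\widetilde G)$ choices of $\widetilde P_0$. A given $\widetilde Q$ is standard for exactly $w(\widetilde M_Q)$ of them. ∎

## 7. Final formulas

### 7.1. The expansion

Let $X\subset\widetilde G$ be the closed subscheme on which every $G$-invariant regular function takes the same value as on $\mathcal O_{\mathfrak o}$. Invariant functions are constant on each coset $\eta U_P$. Hence $\mathbf J_{\mathfrak o}^{\widetilde L}(f)$, the restriction of $f_{\widetilde Q,y}$ to $X$, and $J_{\widetilde M}^{\widetilde L}(\gamma,f)$ for $\gamma\in X$ depend only on the restriction of $f$ to $X$.

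Let $\Gamma(\widetilde M)$ be a set of algebraic representatives for the $M(F_S)$-classes of algebraic points in $(X\cap\widetilde M)(F_S)$.

**Theorem 7.1.1.** *There are finitely supported functions $a_n^{\widetilde M}:\Gamma(\widetilde M)\to\mathbb C$, for $\widetilde M\in\mathcal L_\omega$ and $n\geq1$, with the following property. For every $\widetilde L\in\mathcal L_\omega$ and every $f\in C_c^\infty(\widetilde L(F_S))$,*
$$\mathbf J^{\widetilde L}_{\mathfrak o}(f)=\sum_{\widetilde M\in\mathcal L_\omega,\ \widetilde M\subset\widetilde L}\frac{w(\widetilde M)}{w(\widetilde L)}\sum_{\gamma\in\Gamma(\widetilde M)}a_n^{\widetilde M}(\gamma)\,J_{\widetilde M}^{\widetilde L}(\gamma,f)\tag{6}$$
*for all $n\ge n(f)$. The integer $n(f)$ depends only on a compact set containing the support of $f$ and on a compact open subgroup under which $f$ is bi-invariant.*

*If all the sets $\Gamma(\widetilde M)$ are finite, the coefficients can be chosen independent of $n$.*

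*Proof.* Functions of given support and level form a finite-dimensional space, and countably many such spaces exhaust the test functions. So it suffices to find coefficients satisfying (6) on any given family of finite-dimensional spaces $E^{\widetilde L}\subset C_c^\infty((X\cap\widetilde L)(F_S))$.

We first enlarge these spaces, by decreasing induction on $\dim L$. Let $E_0^{\widetilde L}\subset E^{\widetilde L}$ be the common kernel of the $O_\gamma$, for $\gamma\in\Gamma(\widetilde L)$. By Theorem 4.2.1, each element of a basis of $E_0^{\widetilde L}$ is a finite sum of functions $\omega(y)^{-1}g^y-g$. For each pair $(g,y)$ that occurs, and each proper $\widetilde Q$ in $\widetilde L$ with $\widetilde M_Q\in\mathcal L_\omega$, add $g_{\widetilde Q,y}$ to $E^{\widetilde M_Q}$.

We now construct the coefficients, by increasing induction. Let $I$ be the left side of (6) minus the terms with $\widetilde M\neq\widetilde L$. By (4) and (5),
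$$\omega(y)^{-1}I(g^y)-I(g)=\sum_{\widetilde Q\neq\widetilde L}\frac{w(\widetilde M_Q)}{w(\widetilde L)}\Bigg(\mathbf J_{\mathfrak o}^{\widetilde M_Q}(g_{\widetilde Q,y})-\sum_{\widetilde M\subset\widetilde M_Q}\frac{w(\widetilde M)}{w(\widetilde M_Q)}\sum_\gamma a^{\widetilde M}(\gamma)J_{\widetilde M}^{\widetilde M_Q}(\gamma,g_{\widetilde Q,y})\Bigg).$$
For the pairs $(g,y)$ above, each bracket vanishes. This is the induction hypothesis if $\widetilde M_Q\in\mathcal L_\omega$, and both terms are zero otherwise.

So $I$ vanishes on $E_0^{\widetilde L}$. Its restriction to $E^{\widetilde L}$ is therefore a finite linear combination of the $O_\gamma=J_{\widetilde L}^{\widetilde L}(\gamma,\cdot)$. This defines $a^{\widetilde L}$.

Suppose finally that the $\Gamma(\widetilde M)$ are finite. As the $E^{\widetilde L}$ increase, the solutions of (6) form a decreasing sequence of nonempty affine subspaces of a finite-dimensional space. Such a sequence is eventually constant. ∎

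The finiteness condition holds, for example, for all classes of an inner form of $\mathrm{GL}(n)$, for every $p$.

Only finitely many classes $\mathfrak o$ contribute for a given support [LL, 9.1.2]. Combining the theorem with [LL, 11.3.1] gives the trace formula with both sides in fine form.

**Corollary 7.1.2.** *For $n$ large in terms of the level and support of $f$,*
$$\sum_{\mathfrak o}\ \sum_{\widetilde M\in\mathcal L_\omega}\frac{w(\widetilde M)}{w(\widetilde G)}\sum_\gamma a_{n,\mathfrak o}^{\widetilde M}(\gamma)\,J_{\widetilde M}^{\widetilde G}(\gamma,f)=\mathbf J_{\rm spec}^{\widetilde G}(f,\omega).$$

### 7.2. On fixed coefficients

The expression of the unipotent term of $\mathrm{SL}(2)$ by quadratic characters, which we use below, is that of [La].

**Proposition 7.2.1.** *Let $\widetilde G=G=\mathrm{SL}(2)$, $p=2$ and $S=\{v\}$, and let $\mathfrak o$ be the unipotent class. Then $\mathbf J_{\mathfrak o}$ is not a Radon measure on $G(F_v)$. No formula* (6) *with fixed coefficients holds for all $f$, even if absolutely convergent infinite sums are allowed.*

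*Proof.* The scheme $X$ consists of the matrices $1+\left(\begin{smallmatrix}a&b\\c&a\end{smallmatrix}\right)$ with $a^2=bc$. Let $\Omega\subset X(F_v)$ be the compact open set of integral matrices for which $b$ or $c$ is a unit. Let $\kappa$ be a quadratic character of $C=F^\times\backslash\mathbb A^\times$, ramified exactly at $v$. Define $f^\kappa$ on $\Omega$ as $\kappa_v(b)$ or $\kappa_v(c)$, using whichever entry is a unit, and as $0$ elsewhere on $X(F_v)$. Then $f^\kappa$ is locally constant and $|f^\kappa|=\mathbf 1_\Omega$.

Let $\phi$ be the restriction of the extended function to the upper unipotent group, identified with $\mathbb A$. We have $\phi(0)=\hat\phi(0)=0$, so the truncation terms vanish. By Poisson summation, the function $\Phi(b)=|b|\sum_{\xi\in F^\times}\phi(\xi b)$ has compact support on $C$. Unfolding, and expanding in the characters of the compact group $C/C^2$, we find
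$$\mathbf J_{\mathfrak o}(f^\kappa)=c_1\int_C\Phi(a^2)\,d^\times a=c_2\sum_\chi L(1,\kappa\chi).$$
Here $c_1,c_2>0$ do not depend on $\kappa$, and $\chi$ runs over the finitely many unramified characters with $\chi^2=1$. Every term is positive.

We claim that $L(1,\kappa)$ is unbounded. Fix a finite set $\Sigma$ of places different from $v$. Let $\mathcal G_n$ be the group of characters of $C/C^2$ which have conductor at most $nv$ and are trivial at the places of $\Sigma$. Since $p=2$, its order is $\gg q_v^{n/2}$.

For ramified $\kappa\in\mathcal G_n$, the function $L(s,\kappa)$ is a polynomial in $q^{-s}$ of degree at most some $N=O(n)$. Thus
$$L(1,\kappa)=\sum_{\deg D\le N}\kappa(D)\,q^{-\deg D},$$
where $D$ runs over effective divisors prime to $v$. By orthogonality, the mean of the right side over $\mathcal G_n$ is at least the sum of $q^{-\deg D}$ over those $D$ supported in $\Sigma$. The unramified characters contribute $O(N/|\mathcal G_n|)$ to this mean. Letting $n$ grow, we get
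$$\sup_\kappa L(1,\kappa)\ge\prod_{w\in\Sigma}(1-q_w^{-1})^{-1}.$$
The right side is unbounded as $\Sigma$ grows, which proves the claim.

So $\mathbf J_{\mathfrak o}(f^\kappa)$ is unbounded, and $\mathbf J_{\mathfrak o}$ is not a measure.

Suppose (6) held with fixed coefficients and converged absolutely. Its terms with $M=G$ would be bounded at $f^\kappa$ by $\sum|a^G(\gamma)|\,O_\gamma(\mathbf 1_\Omega)<\infty$. The only other term is a multiple of $J_{M_0}(1,\cdot)$, which is a Radon measure by Proposition 5.2.1. Then $\mathbf J_{\mathfrak o}(f^\kappa)$ would be bounded, a contradiction. ∎
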